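\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\LL}{L(\log L)^{1/2}}

\begin{document}

\title[Weak type bounds for rough square functions]{Weak type bounds for rough square functions in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\in \LL(\Sp^1)$ have mean value zero, and let $\mu_\Omega$ be the associated Marcinkiewicz integral on $\R^2$. We prove that
$$
\|\mu_\Omega f\|_{L^{1,\infty}}\le C\,\|\Omega\|_{\LL}\|f\|_{L^1},
$$
and that this fails in every larger Orlicz class of kernels. The estimate was obtained for $\Omega\in L\log L$ by Fan and Sato in 2001. It follows that the rough maximal operator $M_\Omega$ on $\R^2$ is of weak type $(1,1)$ for $\Omega\in \LL$, which improves the planar case of the $L\log L$ theorem of Christ and Rubio de Francia from 1988. The proof selects a sparse family of line segments, estimates the square of the operator one aperture at a time, and sums over the apertures by an entropy inequality.
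\end{abstract}

\maketitle

\section{Introduction}

A basic question about an operator with a homogeneous kernel is how rough the kernel may be if the operator is to be of weak type $(1,1)$. For singular integrals, A.~Seeger \cite{See} showed that the condition $\Omega\in L\log L$, which Calder\'on and Zygmund had used on $L^p$, also suffices at the endpoint. For square functions and maximal functions the $L^p$ theory needs less than $L\log L$, and the endpoint theory has not matched it.

Let $\Omega\in L^1(\Sp^{n-1})$ have mean value zero, and write $y'=y/|y|$. The Marcinkiewicz integral is the square function
$$
\mu_\Omega f(x)=\Big(\int_0^\infty\Big|\frac1t\int_{|y|\le t}\frac{\Omega(y')}{|y|^{n-1}}f(x-y)\,dy\Big|^2\frac{dt}{t}\Big)^{1/2}.
$$
It was introduced by E.~M.~Stein \cite{St1}, who proved the weak type $(1,1)$ estimate for H\"older continuous $\Omega$. In 1972, T.~Walsh \cite{W} showed that $\mu_\Omega$ is bounded on $L^2$ if $\Omega\in \LL$, and that the exponent $1/2$ cannot be lowered. Al-Salman, Al-Qassem, Cheng and Pan \cite{AACP} extended this to
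\begin{equation}\label{eq:Lp}
\mu_\Omega:L^p\to L^p,\qquad 1<p<\infty,\quad \Omega\in \LL(\Sp^{n-1}).
\end{equation}
At the endpoint, Fan and Sato \cite{FS} proved that
\begin{equation}\label{eq:FS}
\mu_\Omega:L^1\to L^{1,\infty},\qquad \Omega\in L\log L(\Sp^{n-1}).
\end{equation}
This leaves the problem of whether the weak type estimate holds under the hypothesis of \eqref{eq:Lp}.

The problem is tied to an older one, about the maximal operator
$$
M_\Omega f(x)=\sup_{t>0}\frac1{t^n}\int_{|y|\le t}|\Omega(y')f(x-y)|\,dy .
$$
By the method of rotations, $M_\Omega$ is bounded on $L^p$, $p>1$, for every $\Omega\in L^1$. M.~Christ \cite{Ch} proved that it is of weak type $(1,1)$ when $n=2$ and $\Omega\in L^q$, $q>1$. Christ and Rubio de Francia \cite{CR} then obtained
\begin{equation}\label{eq:CR}
M_\Omega:L^1\to L^{1,\infty},\qquad \Omega\in L\log L(\Sp^{n-1}).
\end{equation}
There are also results under hypotheses on the shape of $\Omega$; see \cite{F,Hu}. As far as we know, the size condition in \eqref{eq:FS} and \eqref{eq:CR} has not been weakened in any dimension $n\ge2$.

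In this paper we solve the problem for $\mu_\Omega$ in the plane. The norm below is the Luxemburg norm for the function $t\log^{1/2}(e+t)$.

\begin{theorem}\label{thm:main}
Let $\Omega\in \LL(\Sp^1)$ have mean value zero. Then for all $f\in L^1(\R^2)$ and $\lambda>0$,
\begin{equation}\label{eq:main}
|\{x\in\R^2:\mu_\Omega f(x)>\lambda\}|\le \frac{C}{\lambda}\|\Omega\|_{\LL}\|f\|_{L^1},
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

The hypothesis is optimal. The next statement is the endpoint form of Walsh's example.

\begin{theorem}\label{thm:sharp}
Let $\Phi$ be a Young function with
$\liminf_{t\to\infty}\Phi(t)/(t\log^{1/2}t)=0$.
Then there is $\Omega\in L^1(\Sp^1)$, with mean value zero and $\int\Phi(|\Omega|)<\infty$, such that $\mu_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

For the maximal operator we obtain the following improvement of \eqref{eq:CR}.

\begin{theorem}\label{thm:max}
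Let $\Omega\in \LL(\Sp^1)$. Then for all $f\in L^1(\R^2)$ and $\lambda>0$,
$$
|\{x\in\R^2:M_\Omega f(x)>\lambda\}|\le \frac{C}{\lambda}\|\Omega\|_{\LL}\|f\|_{L^1}.
$$
\end{theorem}

We do not claim that Theorem \ref{thm:max} is sharp, and we do not settle the case $\Omega\in L^1$. We have also been unable to treat $n\ge3$. The main obstacle is estimate \eqref{eq:plane}, which reflects the fact that in the plane only one line is orthogonal to a given frequency.

Our plan resembles the treatment of smooth square functions by Bui and Hormozi \cite{BH}, who follow Lerner \cite{L}. There a stopping time produces a sparse family, the \emph{square} of the operator is estimated in terms of that family with explicit dependence on the aperture, and the apertures are summed last. Their stopping time is the local mean oscillation formula on cubes. It cannot be used as it stands, since our kernel has neither smoothness nor a pointwise size bound. We use a selection of a sparse family of line segments. Our aperture is the angle of a sector of directions.

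To see what has to be gained, suppose that $\|\Omega\|_1=1$ and $|\Omega|\le2^N$. For each Calder\'on--Zygmund cube, all but about $N$ scales are handled by the $L^2$ argument of \cite{Ch}. The proofs of \eqref{eq:FS} and \eqref{eq:CR} estimate the remaining scales in $L^1$, which costs $N$. We show that, outside an exceptional set, their total $L^2$ energy is of order $N$. This costs only $N^{1/2}$.

Several ideas are borrowed. The selection is a version of the filling scheme of Chacon and Ornstein \cite{CO}, with all directions filling the same space. Exceptional sets adapted to a singular kernel were used by Seeger, Tao and Wright \cite{STW}. The orthogonality between directions is in the spirit of C\'ordoba's estimate for the Kakeya maximal function \cite{Co}, and the sum over apertures uses de Bruijn's identity \cite{Sta}.

The paper is arranged as follows. Section~\ref{Sect:2} collects auxiliary estimates. In Section~\ref{Sect:3} we construct the sparse family of segments and prove the $L^2$ estimate attached to it. Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:max} are proved in Section~\ref{Sect:4}.

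We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. Squares have sides parallel to the axes, and $\ell(Q)$ is the side length of $Q$.

\section{Preliminaries}\label{Sect:2}

\subsection{Rough kernels}
For $f\in L^1(\R^2)$ and a.e.\ $x$, the inner integral in $\mu_\Omega f(x)$ converges absolutely for all $t$. Put
$$
K_t^\Omega(y)=\frac{\Omega(y')}{t|y|}\chi_{\{t/2<|y|\le t\}},\qquad
\widetilde\mu_\Omega f=\Big(\int_0^\infty|K_t^\Omega*f|^2\frac{dt}t\Big)^{1/2}.
$$
The inner average in $\mu_\Omega f$ equals $\sum_{k\ge0}2^{-k}K^\Omega_{2^{-k}t}*f$. Hence, by Minkowski's inequality,
\begin{equation}\label{eq:annular}
\mu_\Omega f\le2\,\widetilde\mu_\Omega f .
\end{equation}

The next two lemmas are known, and we include their short proofs. The first is due to Walsh \cite{W}.

\begin{lemma}\label{lem:L2}
If $\Omega$ has mean value zero and $\|\Omega\|_{\LL}\le1$, then $\|\mu_\Omega f\|_2\lesssim\|f\|_2$.
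\end{lemma}

\begin{proof}
Let $a(\xi)=\int_{\Sp^1}\Omega(\theta)\int_0^1e^{-ir\xi\cdot\theta}dr\,d\theta$. By Plancherel's theorem it suffices to bound $\int_0^\infty|a(t\xi)|^2dt/t$ for $|\xi|=1$. For $t\le1$ the cancellation gives $|a(t\xi)|\lesssim t$. For $t\ge1$ the inner integral is at most $\min\{1,2/(t|\xi\cdot\theta|)\}$, so
$$
\Big(\int_1^\infty|a(t\xi)|^2\frac{dt}t\Big)^{1/2}\lesssim\int_{\Sp^1}|\Omega(\theta)|\log^{1/2}\frac{e}{|\xi\cdot\theta|}\,d\theta\lesssim1 .
$$
In the last step we split the circle according to whether $|\Omega(\theta)|\le|\xi\cdot\theta|^{-1/2}$.
\end{proof}

The second is the single scale case of the argument in \cite{Ch}.

\begin{lemma}\label{lem:Christ}
Let $\Omega\in L^\infty(\Sp^1)$, $t>0$ and $s\ge1$. Let $B=\sum_Qb_Q$, where the squares $Q$ are disjoint and have a common side length $\ell\le2^{-s}t$, each $b_Q$ is supported in $Q$, $\int b_Q=0$ and $\|b_Q\|_1\le|Q|$. Then
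$$
\|K_t^\Omega*B\|_2^2\lesssim2^{-s/2}\|\Omega\|_\infty^2\|B\|_1 .
$$
\end{lemma}

\begin{proof}
By scaling we may take $t=1$ and $\|\Omega\|_\infty=1$. Let $K=K_1^\Omega$, $\widetilde K(y)=\overline{K(-y)}$ and $\delta=2^{-s/2}$. It suffices to show that $|K*\widetilde K*B|\lesssim\delta$. Write
$$
K*\widetilde K(z)=\int K(y)\overline{K(y-z)}\,dy=k_1(z)+k_2(z),
$$
where $k_1$ is the part of the integral with $|y'\wedge(y-z)'|\ge\delta$, and $\wedge$ denotes the determinant of two vectors. In polar coordinates,
$$
k_1=\iint_{|\theta\wedge\vartheta|\ge\delta}\Omega(\theta)\overline{\Omega(\vartheta)}\,\frac{\chi_{\Pi(\theta,\vartheta)}}{|\theta\wedge\vartheta|}\,d\theta\,d\vartheta,
\qquad \Pi(\theta,\vartheta)=\{r\theta-r_1\vartheta: r,r_1\in[\tfrac12,1]\}.
$$
Only squares meeting the boundary of the parallelogram $x-\Pi$ contribute to $\chi_\Pi*B(x)$, and their total area is $O(\ell)$. Thus $|k_1*B|\lesssim\ell/\delta\le\delta$.

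In the integral defining $k_2(z)$ we have $|y|\le1$ and $|y\wedge z|<\delta$. Hence $|k_2(z)|\lesssim\min\{1,\delta/|z|\}$, and $k_2$ is supported in $|z|\le2$. As $\ell\le\delta$, this majorant varies by a bounded factor on each square of side $\ell$. Therefore
$|k_2*B|\lesssim\int_{|z|\le4}\min\{1,\delta/|z|\}\,dz\lesssim\delta$.
\end{proof}

\subsection{Carleson measures}
Let $P_t(x)=\frac{t}{2\pi}(t^2+|x|^2)^{-3/2}$ be the Poisson kernel on $\R^2$. We use Carleson's embedding theorem (see \cite[Ch.~II, \S2]{St2}): if $\sigma$ is a positive measure on $\R^2\times(0,\infty)$ with $\sigma(D\times(0,\ell(D)])\le\Lambda|D|$ for every square $D$, then
\begin{equation}\label{eq:Carleson}
\int|P_t*g(x)|^2\,d\sigma(x,t)\lesssim\Lambda\|g\|_2^2 .
\end{equation}
Define $\rho(\xi)=(1+|\xi|)^{-4}-(1+2|\xi|)^{-4}$. By the mean value theorem,
\begin{equation}\label{eq:rho}
\rho(\xi)\gtrsim|\xi|(1+|\xi|)^{-5}.
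\end{equation}
Here and below, $0/0$ is read as $0$.

\begin{lemma}\label{lem:Carleson}
For $k$ in a finite set, let $i_k\in\Z$, $G_k\in L^1(\R^2)$ and $S_k\ge0$, with $G_k=0$ wherever $S_k=0$. Suppose that
$$
\sum_{k:\,2^{i_k}\le\ell(D)}\int_DS_k\le\Lambda|D|\qquad\text{for every square }D.
$$
Then
$$
\sum_{j\in\Z}\int\rho(2^j\xi)\Big|\sum_{k:\,i_k\le j}\widehat{G_k}(\xi)\Big|^2d\xi\lesssim\Lambda\sum_k\int\frac{|G_k|^2}{S_k}.
$$
\end{lemma}

\begin{proof}
Let $t_k=2^{i_k}$ and $H=\frac16\int_0^\infty a^3e^{-a}P_a\,da$. Then $\widehat H(\xi)=(1+|\xi|)^{-4}$. Also $0\le H\lesssim P_1$, because $P_a\le\max\{a,a^{-2}\}P_1$. Write $H_t=t^{-2}H(\cdot/t)$.

We expand the square. The sum in $j$ telescopes, so the left side equals
$$
(2\pi)^2\sum_{k,l}\iint H_{\max\{t_k,t_l\}}(x-y)\,G_k(x)\overline{G_l(y)}\,dx\,dy .
$$
Since $H_{\max\{t_k,t_l\}}\lesssim P_{t_k+t_l}=P_{t_k}*P_{t_l}$, this is at most a constant times $\|\sum_kP_{t_k}*|G_k|\|_2^2$. For $g\ge0$ with $\|g\|_2=1$,
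$$
\sum_k\int|G_k|\,P_{t_k}*g\le\Big(\sum_k\int\frac{|G_k|^2}{S_k}\Big)^{1/2}\Big(\sum_k\int(P_{t_k}*g)^2S_k\Big)^{1/2}.
$$
By \eqref{eq:Carleson}, applied to $\sigma=\sum_kS_k\,dx\otimes\delta_{t_k}$, the last factor is $O(\Lambda^{1/2})$.
\end{proof}

\subsection{An entropy inequality}
On $\R$ let $\gamma(v)=(4\pi)^{-1/2}e^{-v^2/4}$ and $\psi=\gamma'$. For $\alpha>0$ put $\gamma_\alpha=\alpha^{-1}\gamma(\cdot/\alpha)$ and $\psi_\alpha=\alpha^{-1}\psi(\cdot/\alpha)$. We have $\widehat\gamma(\zeta)=e^{-\zeta^2}$ and $\widehat\psi(\zeta)=i\zeta e^{-\zeta^2}$. It follows that for $g\in L^1(\R)$,
\begin{equation}\label{eq:reproducing}
g-\gamma_{\sqrt2}*g=-4\lim_{\varepsilon\to0}\int_\varepsilon^1\psi_\alpha*\psi_\alpha*g\,\frac{d\alpha}\alpha\qquad\text{in }L^1(\R).
\end{equation}

\begin{lemma}\label{lem:entropy}
Let $q\ge1$, and let $0\le g\le2^q$ be supported in $[-1,1]$. Then
$$
\int_0^1\!\!\int_\R\frac{|\psi_\alpha*g(u)|^2}{\gamma_\alpha*g(u)}\,du\,\frac{d\alpha}\alpha\lesssim q\,\big(\|g\|_1+2^{-q}\big).
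$$
\end{lemma}

\begin{proof}
We may assume that $a=\|g\|_1>0$. The function $w_s=a^{-1}\gamma_{\sqrt s}*g$ is a probability density and solves $\partial_sw=\partial_u^2w$. For $s>0$ it is positive and has Gaussian decay, and $\partial_u\log w_s$ grows at most linearly. Integration by parts therefore gives de Bruijn's identity
$$
\mathcal E'(s)=-\int\frac{|\partial_uw_s|^2}{w_s}\,du,\qquad\text{where }\ \mathcal E(s)=\int w_s\log w_s\,du .
$$
With $s=\alpha^2$, the integral in the lemma equals $\frac a2(\mathcal E(0+)-\mathcal E(1))$. Clearly $\mathcal E(s)\le\log(2^q/a)$. Also $\mathcal E(1)\ge-C$, because $w_1(u)\gtrsim e^{-u^2/2}$ and $\int u^2w_1\,du\lesssim1$.

The integral is thus at most $Ca\log(e+2^q/a)$. This expression increases with $a$, and it is $O(qa)$ for $a\ge2^{-q}$. The lemma follows.
\end{proof}

\section{Sparse families of segments}\label{Sect:3}

The following data are fixed in this section. All functions are Borel.
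\begin{enumerate}[(H1)]
\item The set $E$ is a finite union of disjoint dyadic squares $Q$. The function $h\ge0$ vanishes outside $E$ and satisfies $\int_Qh\le|Q|$ for each $Q$. For $x\in Q$ we define $j(x)$ by $\ell(Q)=2^{j(x)}$.
\item The functions $\omega:[-1,1]\to[0,\infty)$ and $N:[-1,1]\to\{1,2,\dots\}$ satisfy
$$
\omega\le2^N,\qquad\int_{-1}^1\omega(v)N(v)^{1/2}dv\le1 .
$$
\end{enumerate}
In this section we also assume that $N$ is bounded. No constant will depend on the bound.

We describe directions by their slopes and write $e_v=(1,v)$. Fix $\phi\in C_c^\infty((\frac18,4))$ with $\phi\ge0$, $\int\phi=1$ and $\phi>0$ on $[\frac14,2]$. Let $\phi_j(r)=2^{-j}\phi(2^{-j}r)$. For a function $F$ on $\R^2\times\R$ put
$$
A_jF(y)=\iint\phi_j(r)F(y-re_v,v)\,dr\,dv .
$$
For nonnegative $F$ and $g$ we have
\begin{equation}\label{eq:adjoint}
\int g\,A_jF\,dy=\iint F(x,v)\int\phi_j(r)g(x+re_v)\,dr\,dx\,dv .
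\end{equation}
Functions on $E\times[-1,1]$ are extended by zero, and $h\omega$ stands for $h(x)\omega(v)$. On $E\times[-1,1]$ we define a set of scales and a measure by
$$
J(x,v)=\{j\in\Z:\ j(x)<j\le j(x)+8N(v)\},\qquad d\nu=h\,\omega N^{1/2}\,dx\,dv .
$$
By (H2), the total mass of $\nu$ is at most $\|h\|_1$.

Let $\tau:E\times[-1,1]\to\Z\cup\{\infty\}$. To each $(x,v)$ with $\tau(x,v)<\infty$ we attach the segment
$$
I_\tau(x,v)=\{x+re_v:\ 0\le r\le2^{\tau(x,v)+1}\}.
$$
We call $\tau$ \emph{sparse} if the following conditions hold.
\begin{enumerate}[(S1)]
\item If $\tau(x,v)<\infty$, then $\tau(x,v)-1\in J(x,v)$.
\item For every closed parallelogram $R$,
$$
\nu\big(\{(x,v):\ \tau(x,v)<\infty,\ I_\tau(x,v)\subset R\}\big)\le|R| .
$$
\end{enumerate}
Condition (S2) is the analogue of the packing property of a sparse family of cubes. It will arise for the same reason: each segment reserves a share of the plane, and the shares add up to at most one at every point.

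\begin{lemma}\label{lem:select}
There exist a sparse $\tau$ and a set $X\subset\R^2$ with $|X|\le2\|h\|_1$ such that
\begin{equation}\label{eq:early}
\sum_jA_j\big(h\omega\,\chi_{\{j\in J,\ j<\tau\}}\big)(y)\le1\qquad\text{for all }y\notin X .
\end{equation}
\end{lemma}

\begin{proof}
Let $j_0=\min_Ej(x)$. For $j\ge j_0$ we construct functions $0\le U_j\le1$ on $\R^2$ and $d_j\ge0$ on $E\times[-1,1]$. The value $U_j(y)$ records how much of the point $y$ has been reserved, and $d_j(x,v)$ how much the ray $(x,v)$ has reserved.

Start with $U_{j_0}=0$ and $d_{j_0}=0$. For $j>j_0$ define successively
\begin{gather*}
\mathcal P_j=\{(x,v):\ j\in J(x,v),\ d_{j-1}(x,v)<1\},\qquad
Y_j=A_j\big(h\omega N^{1/2}\chi_{\mathcal P_j}\big),\\
\beta_j=\min\Big\{1,\frac{1-U_{j-1}}{Y_j}\Big\},\qquad U_j=U_{j-1}+\beta_jY_j,\\
d_j(x,v)=d_{j-1}(x,v)+\chi_{\mathcal P_j}(x,v)\int\phi_j(r)\beta_j(x+re_v)\,dr .
\end{gather*}
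We take $\beta_j=1$ where $Y_j=0$. Where $Y_j=\infty$ we take $\beta_j=\beta_jY_j=0$. The latter set is null, since $Y_j\in L^1$.

Both sequences are nondecreasing. Let $U$ and $d$ be their limits. Then $U\le1$. Also $d\le2$, because $d_j$ grows by at most $1$ in each step and stops growing once it reaches $1$. By \eqref{eq:adjoint},
$$
\int U\,dy=\sum_j\int\beta_jY_j\,dy=\int d\;d\nu\le2\|h\|_1 .
$$
Hence the set $X=\{U=1\}\cup\bigcup_j\{Y_j=\infty\}$ has measure at most $2\|h\|_1$.

Let $\tau(x,v)$ be the least $j>j_0$ with $d_{j-1}(x,v)\ge1$, and let $\tau(x,v)=\infty$ if there is none. Then $\mathcal P_j=\{j\in J,\ j<\tau\}$. Condition (S1) holds because $d_j(x,v)$ changes only when $j\in J(x,v)$.

Let $y\notin X$. Then $\beta_j(y)=1$ for all $j$, since otherwise $U_j(y)=1$. Thus $\sum_jY_j(y)=U(y)<1$. As $N\ge1$, this gives \eqref{eq:early}.

It remains to check (S2). Let $\mathcal T$ be the set that appears there, so that $d\ge1$ on $\mathcal T$. If $(x,v)\in\mathcal T\cap\mathcal P_j$ and $\phi_j(r)\ne0$, then $0<r\le2^{j+2}\le2^{\tau(x,v)+1}$, and so $x+re_v\in R$. Using \eqref{eq:adjoint} again,
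$$
\nu(\mathcal T)\le\sum_j\int_{\mathcal P_j}\int\phi_j(r)(\chi_R\beta_j)(x+re_v)\,dr\,d\nu=\sum_j\int_R\beta_jY_j=\int_RU\le|R| .\qedhere
$$
\end{proof}

The scales $j\ge\tau$ are controlled by the next estimate. From now on, $\gamma_\alpha*F$ and $\psi_\alpha*F$ denote convolutions in the variable $v$, and $\widehat F$ is the Fourier transform in $x$. We put
$$
A_j^\sharp F=A_j\big(F-\gamma_{\sqrt2}*F\big).
$$

\begin{prop}\label{prop:energy}
Let $\tau$ be sparse, and let $F_j=h\omega\,\chi_{\{\tau\le j\}}$. Then
$$
\sum_{j\in\Z}\|A_j^\sharp F_j\|_2^2\lesssim\|h\|_1 .
$$
\end{prop}

\begin{proof}
We first separate the directions and the apertures. For $u\in\R$ and $0<\alpha<1$, let $L=L_{u,\alpha}$ be the linear map
$$
L(z_1,z_2)=(z_1,\,uz_1+\alpha z_2).
$$
It has determinant $\alpha$, and $L^T\xi=(\xi_1+u\xi_2,\,\alpha\xi_2)$. For $F\in L^1(\R^2\times\R)$ we have
$$
\widehat{A_jF}(\xi)=\int\widehat F(\xi,v)\,\widehat\phi\big(2^j(\xi_1+v\xi_2)\big)\,dv .
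$$
Inserting \eqref{eq:reproducing}, we obtain
\begin{equation}\label{eq:rep}
\widehat{A_j^\sharp F}(\xi)=-4\int_0^1\!\!\int_\R m(2^jL_{u,\alpha}^T\xi)\,(\psi_\alpha*\widehat F)(\xi,u)\,du\,\frac{d\alpha}\alpha,
\end{equation}
where
$$
m(\eta)=\int\psi(v)\,\widehat\phi(\eta_1+v\eta_2)\,dv=i\eta_2\int r\phi(r)e^{-r^2\eta_2^2}e^{-ir\eta_1}dr .
$$
Since $\phi$ is supported in $[\frac18,4]$, integration by parts gives $|m(\eta)|\lesssim|\eta_2|(1+|\eta|)^{-4}$. In particular, \eqref{eq:rep} converges absolutely.

Fix $j$ and $\xi$ with $\xi_2\ne0$. The substitution $\eta=2^jL^T_{u,\alpha}\xi$ is injective in $(u,\alpha)$, and it turns $\alpha^{-2}du\,d\alpha$ into $\eta_2^{-2}d\eta$. Hence, by \eqref{eq:rho},
\begin{equation}\label{eq:plane}
\int_0^1\!\!\int_\R\frac{|m(2^jL^T\xi)|^2}{\rho(2^jL^T\xi)}\,\frac{du\,d\alpha}{\alpha^2}\lesssim\int_{\R^2}\frac{d\eta}{|\eta|(1+|\eta|)^3}\lesssim1 .
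\end{equation}
We apply the Cauchy--Schwarz inequality in \eqref{eq:rep}, and then Plancherel's theorem. This gives
\begin{equation}\label{eq:reduction}
\sum_j\|A_j^\sharp F_j\|_2^2\lesssim\int_0^1\!\!\int_\R\mathcal I(u,\alpha)\,du\,d\alpha,
\end{equation}
where
$$
\mathcal I(u,\alpha)=\sum_j\int\rho(2^jL^T\xi)\,\big|(\psi_\alpha*\widehat{F_j})(\xi,u)\big|^2d\xi .
$$

Next we estimate $\mathcal I(u,\alpha)$ for a fixed direction $u$ and aperture $\alpha$. For integers $q\ge1$ and $i$, let
\begin{gather*}
F_{q,i}=h\omega\,\chi_{\{N=q,\ \tau=i\}},\\
G_{q,i}(x)=(\psi_\alpha*F_{q,i})(x,u),\qquad S_{q,i}(x)=q^{1/2}(\gamma_\alpha*F_{q,i})(x,u).
\end{gather*}
Only finitely many $F_{q,i}$ are nonzero, and $F_j=\sum_q\sum_{i\le j}F_{q,i}$. Moreover, $G_{q,i}=0$ wherever $S_{q,i}=0$.

Let $D$ be a closed square of side $\ell$, and let $k\ge1$ be an integer. Suppose that $x\in L(D)$, $|v-u|\le k\alpha$ and $2^{\tau(x,v)}\le\ell$. Since $re_v=L(r,r(v-u)/\alpha)$, the segment $I_\tau(x,v)$ lies in the parallelogram
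$$
L\big(D+[0,2\ell]\times[-2k\ell,2k\ell]\big),
$$
whose area is at most $15k\alpha\ell^2$. By (S2), the set of all such $(x,v)$ has $\nu$-measure at most $15k\alpha\ell^2$. Therefore
\begin{align*}
\sum_q\sum_{i:\,2^i\le\ell}\int_DS_{q,i}(Lz)\,dz
&=\frac1\alpha\int_{\{x\in L(D),\ 2^\tau\le\ell\}}\gamma_\alpha(u-v)\,d\nu(x,v)\\
&\le\frac1{\alpha^2}\sum_{k\ge1}\gamma(k-1)\cdot15k\alpha\ell^2\lesssim\frac{|D|}\alpha .
\end{align*}
So Lemma \ref{lem:Carleson} applies to the functions $G_{q,i}\circ L$ and $S_{q,i}\circ L$, with $\Lambda=C/\alpha$. Using $\widehat G(\xi)=\alpha\,\widehat{G\circ L}(L^T\xi)$, we get
\begin{equation}\label{eq:aperture}
\begin{aligned}
\mathcal I(u,\alpha)&=\alpha\sum_j\int\rho(2^j\zeta)\Big|\sum_q\sum_{i\le j}\widehat{G_{q,i}\circ L}(\zeta)\Big|^2d\zeta\\
&\lesssim\sum_{q,i}\int\frac{|G_{q,i}(Lz)|^2}{S_{q,i}(Lz)}\,dz=\frac1\alpha\sum_{q,i}\int\frac{|G_{q,i}(x)|^2}{S_{q,i}(x)}\,dx .
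\end{aligned}
\end{equation}

Finally we sum over the apertures. For fixed $x$ we have $F_{q,i}(x,\cdot)=h(x)g_{x,q,i}$, where
$$
g_{x,q,i}=\omega\,\chi_{\{N=q,\ \tau(x,\cdot)=i\}}\le2^q .
$$
By (S1), for given $x$ and $q$ at most $8q$ of the functions $g_{x,q,i}$ are nonzero. Their integrals add up to at most
\begin{equation}\label{eq:aq}
a_q:=\int_{\{N=q\}}\omega\,dv,\qquad\text{and}\qquad\sum_qq^{1/2}a_q\le1\ \text{ by (H2)}.
\end{equation}
Combining \eqref{eq:reduction}, \eqref{eq:aperture} and Lemma \ref{lem:entropy}, we conclude that
\begin{align*}
\sum_j\|A_j^\sharp F_j\|_2^2&\lesssim\int h(x)\sum_{q,i}q^{-1/2}\int_0^1\!\!\int_\R\frac{|\psi_\alpha*g_{x,q,i}|^2}{\gamma_\alpha*g_{x,q,i}}\,du\,\frac{d\alpha}\alpha\,dx\\
&\lesssim\|h\|_1\sum_{q\ge1}q^{1/2}\big(a_q+8q\,2^{-q}\big)\lesssim\|h\|_1 .\qedhere
\end{align*}
\end{proof}

\section{Proof of main results}\label{Sect:4}

We first combine the two results of Section~\ref{Sect:3} into a weak type estimate for a square function with a positive kernel.

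\begin{prop}\label{prop:positive}
Assume \textup{(H1)} and \textup{(H2)}, and let $W_j=A_j(h\omega\,\chi_{\{j\in J\}})$. Then
$$
\Big|\Big\{y\in\R^2:\ \Big(\sum_jW_j(y)^2\Big)^{1/2}>2\Big\}\Big|\lesssim\|h\|_1 .
$$
\end{prop}

\begin{proof}
We may assume that $N$ is bounded. Indeed, we can replace $\omega$ by $\omega\chi_{\{N\le M\}}$ and $N$ by $\min\{N,M\}$, and then let $M\to\infty$ using monotone convergence.

Take $\tau$ and $X$ from Lemma \ref{lem:select}, and put
$$
T_j=h\omega\,\chi_{\{j\in J,\ j\ge\tau\}} .
$$
By \eqref{eq:early}, outside $X$ we have $(\sum_jW_j^2)^{1/2}\le1+(\sum_j(A_jT_j)^2)^{1/2}$. By Chebyshev's inequality it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_j\|A_jT_j\|_2^2\lesssim\|h\|_1 .
\end{equation}
We write $A_jT_j=A_j^\sharp T_j+A_j(\gamma_{\sqrt2}*T_j)$.

For the first term, let $\tau^+(x,v)=j(x)+8N(v)+1$ where $\tau<\infty$, and let $\tau^+=\infty$ elsewhere. By (S1) we have $\tau\le\tau^+$.  Thus $I_\tau\subset I_{\tau^+}$, and $\tau^+$ is sparse as well. Since
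$$
T_j=h\omega\,\chi_{\{\tau\le j\}}-h\omega\,\chi_{\{\tau^+\le j\}},
$$
two applications of Proposition \ref{prop:energy} give $\sum_j\|A_j^\sharp T_j\|_2^2\lesssim\|h\|_1$.

For the second term, a change of variables shows that
$$
A_j(\gamma_{\sqrt2}*T_j)(y)=\iint\frac{\phi_j(z_1)}{z_1}\,\gamma_{\sqrt2}\Big(\frac{z_2}{z_1}-v\Big)T_j(y-z,v)\,dz\,dv .
$$
For $|v|\le1$ this kernel is at most $CP_{2^j}(z)$. With $a_q$ as in \eqref{eq:aq}, it follows that
$$
0\le A_j(\gamma_{\sqrt2}*T_j)\lesssim\sum_qa_q\,P_{2^j}*h_{j,q},\qquad h_{j,q}(x)=h(x)\chi_{\{j-8q\le j(x)<j\}} .
$$
The squares that carry $h_{j,q}$ have side less than $2^j$, so (H1) gives $P_{2^j}*h_{j,q}\lesssim1$. Hence
$$
\sum_j\|P_{2^j}*h_{j,q}\|_2^2\lesssim\sum_j\|h_{j,q}\|_1\le8q\|h\|_1 .
$$
By Minkowski's inequality and \eqref{eq:aq},
$$
\Big(\sum_j\|A_j(\gamma_{\sqrt2}*T_j)\|_2^2\Big)^{1/2}\lesssim\sum_qa_qq^{1/2}\|h\|_1^{1/2}\le\|h\|_1^{1/2}.
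$$
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By homogeneity we may assume that $\|\Omega\|_{\LL}=1$, and it suffices to show that
$$
|\{\mu_\Omega f>C_0\}|\lesssim\|f\|_1
$$
for some absolute constant $C_0$.

Let $f=g+b$, with $b=\sum_Qb_Q$, be the dyadic Calder\'on--Zygmund decomposition at height $1/8$. The squares $Q$ are disjoint, each $b_Q$ is supported in $Q$, and
$$
\int b_Q=0,\quad\|b_Q\|_1\le|Q|,\quad\sum_Q|Q|\le8\|f\|_1,\quad\|b\|_1\le2\|f\|_1,\quad\|g\|_2^2\le\|f\|_1 .
$$
Lemma \ref{lem:L2} gives $|\{\mu_\Omega g>1\}|\lesssim\|f\|_1$. In view of \eqref{eq:annular}, it remains to estimate $\widetilde\mu_\Omega b$.

We may assume that there are finitely many squares. To see this, let $b^{(n)}$ be the partial sums of $\sum_Qb_Q$, so that $|b^{(n)}|\le|b|$. By dominated convergence and Fatou's lemma, $\widetilde\mu_\Omega b\le\liminf_n\widetilde\mu_\Omega b^{(n)}$ a.e.

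Let $E^*=\bigcup_Q5Q$, so that $|E^*|\lesssim\|f\|_1$. Put
$$
B_i=\sum_{\ell(Q)=2^i}b_Q,\qquad\Omega_s=\Omega\,\chi_{\{|\Omega|\le2^{s/8}\}} .
$$
If $2^j<t\le2^{j+1}$ and $i\ge j$, then $K_t^\Omega*B_i$ vanishes a.e.\ outside $E^*$. Hence $\widetilde\mu_\Omega b\le\mathrm I+\mathrm{II}$ a.e.\ outside $E^*$, where
\begin{align*}
\mathrm I&=\sum_{s\ge1}\Big(\sum_j\int_{2^j}^{2^{j+1}}\big|K_t^{\Omega_s}*B_{j-s}\big|^2\frac{dt}t\Big)^{1/2},\\
\mathrm{II}&=\Big(\sum_j\int_{2^j}^{2^{j+1}}\Big|\sum_{s\ge1}K_t^{\Omega-\Omega_s}*B_{j-s}\Big|^2\frac{dt}t\Big)^{1/2}.
\end{align*}
By Lemma \ref{lem:Christ},
$$
\|\mathrm I\|_2\lesssim\sum_{s\ge1}2^{s/8}2^{-s/4}\|b\|_1^{1/2}\lesssim\|f\|_1^{1/2},
$$
and so $|\{\mathrm I>1\}|\lesssim\|f\|_1$.

No cancellation is needed for $\mathrm{II}$. The function $h=|b|$ satisfies (H1). For $2^j<t\le2^{j+1}$,
\begin{equation}\label{eq:near}
\Big|\sum_{s\ge1}K_t^{\Omega-\Omega_s}*B_{j-s}(y)\Big|\le2^{-j}\int_{\Sp^1}|\Omega(\theta)|\int_{2^{j-1}}^{2^{j+1}}\sum_{1\le s<8\log_2|\Omega(\theta)|}|B_{j-s}(y-r\theta)|\,dr\,d\theta .
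\end{equation}
Split $\Sp^1$ into four equal arcs centered at $(\pm1,0)$ and $(0,\pm1)$. Rotation by $\pi/2$ preserves dyadic squares up to null sets, so it is enough to treat the arc $\theta=e_v/|e_v|$, $|v|\le1$. On this arc put
$$
\omega(v)=c\,|\Omega(\theta)|,\qquad N(v)=\big\lceil\log_2(2+|\Omega(\theta)|)\big\rceil .
$$
If $c>0$ is a small absolute constant, then (H2) holds by the normalization of $\Omega$.

Substitute $r\theta=r_1e_v$ in \eqref{eq:near}. Then $2^{j-2}\le r_1\le2^{j+1}$ and $dr\,d\theta\le dr_1\,dv$. The restriction on $s$ implies that $j\in J(y-r_1e_v,v)$ wherever the integrand is nonzero. The contribution of the arc is therefore at most $CW_j(y)$, uniformly in $t$. Applying Proposition \ref{prop:positive} to each of the four arcs, we get $|\{\mathrm{II}>C_1\}|\lesssim\|f\|_1$ for an absolute constant $C_1$. This proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
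Choose $H_k\ge144$, $k\ge1$, with
$$
\Phi(H_k)\le k^{-3}H_k\log^{1/2}H_k,
$$
and put $c_k=k\log^{-1/2}H_k$ and $\delta_k=c_k/H_k$. We let $H_k$ increase so fast that $c_k\le2^{-k}$ and $\delta_{k+1}<\delta_k/2$.

Write $\theta=(\cos\vartheta,\sin\vartheta)$. Let $\Omega=H_k$ for $\delta_k<\vartheta<2\delta_k$. For $\pi/4<\vartheta<3\pi/4$, let $\Omega$ be the negative constant whose integral over this arc is $-\sum_kc_k$. Let $\Omega=0$ elsewhere. Then $\Omega$ is integrable and has mean value zero. Also $\int\Phi(|\Omega|)<\infty$, since $\sum_k\delta_k\Phi(H_k)\le\sum_kk^{-2}$.

Fix $k$. Let $R=1/(2\delta_k)$ and $f=\chi_{[0,2R]\times[0,2]}$, and let $x\in[R,2R]\times[1,2]$. If $\delta_k<\vartheta<2\delta_k$ and $0\le r\le R$, then $f(x-r\theta)=1$. If $\pi/4<\vartheta<3\pi/4$ and $r>3$, then $f(x-r\theta)=0$. Hence, for $6/c_k\le t\le R$,
$$
\frac1t\int_{\Sp^1}\Omega(\theta)\int_0^tf(x-r\theta)\,dr\,d\theta\ge c_k-\frac3t\ge\frac{c_k}2 .
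$$
It follows that
$$
\mu_\Omega f(x)^2\ge\frac{c_k^2}4\log\frac{H_k}{12}\ge\frac{k^2}8
$$
on a set of measure $R=\|f\|_1/4$. Since $k$ is arbitrary, $\mu_\Omega$ is not of weak type $(1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
We may assume that $f\ge0$. The function $\Omega_0=|\Omega|-\frac1{2\pi}\|\Omega\|_1$ has mean value zero, and $\|\Omega_0\|_{\LL}\lesssim\|\Omega\|_{\LL}$. Let $M$ be the Hardy--Littlewood maximal operator. For $r\le t\le2r$,
\begin{align*}
\frac1{r^2}\int_{|y|\le r}|\Omega(y')|f(x-y)\,dy&\le\frac2t\int_{|y|\le t}\frac{|\Omega(y')|}{|y|}f(x-y)\,dy\\
&\le2\,\Big|\frac1t\int_{|y|\le t}\frac{\Omega_0(y')}{|y|}f(x-y)\,dy\Big|+C\|\Omega\|_1Mf(x).
\end{align*}
We average over $t\in[r,2r]$ with respect to $dt/t$, apply the Cauchy--Schwarz inequality, and take the supremum over $r$. This gives
$$
M_\Omega f\lesssim\mu_{\Omega_0}f+\|\Omega\|_1Mf\qquad\text{a.e.}
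$$
The theorem now follows from Theorem \ref{thm:main} and the weak type $(1,1)$ of $M$.
\end{proof}

\end{document}
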